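\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{question}[prop]{Question}

\newcommand{\dt}{\frac{\partial}{\partial t}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left< #1 \right>}
\newcommand{\gD}{\Delta}
\newcommand{\N}{\nabla}
\renewcommand{\bar}[1]{\overline{#1}}
\newcommand{\Nb}{\bar{\nabla}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ddb}{\sqrt{-1} \del \delb}
\newcommand{\bi}{\bar{i}}
\newcommand{\bj}{\bar{j}}
\newcommand{\bk}{\bar{k}}
\newcommand{\bl}{\bar{l}}
\newcommand{\bp}{\bar{p}}
\newcommand{\bq}{\bar{q}}
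\newcommand{\UU}{\mathcal U}
\newcommand{\seven}{\mbox{VII}}
\renewcommand{\Re}{\operatorname{Re}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The existence time of pluriclosed flow on surfaces]{The existence time of pluriclosed flow on complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove the Streets--Tian conjecture on the maximal existence time of pluriclosed flow for every compact complex surface whose minimal model is not of Class $\seven^+$. This includes all Hopf, Inoue, Kodaira and non-K\"ahler elliptic surfaces, and all of their blowups. On an arbitrary compact surface we show that the flow exists as long as the Chern scalar curvature is bounded above. On minimal Class $\seven^+$ surfaces we rule out finite time singularities of Type I. The main tool is a differential Harnack inequality for the one-form potential of the flow.
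\end{abstract}


\maketitle

\section{Introduction}

In \cite{ST1} Streets and Tian extended K\"ahler-Ricci flow to Hermitian metrics which are \emph{pluriclosed}, meaning that $\del \delb \omega = 0$. The purpose of this article is to determine how long their flow exists on complex surfaces.

Let $(M^{2n}, g, J)$ be a compact connected Hermitian manifold. Write $\Omega$ for the curvature of the Chern connection $\N$ and $T_{i j \bk} = \del_i g_{j \bk} - \del_j g_{i \bk}$ for its torsion, and set
\begin{gather*}
S_{k \bl} = g^{i \bj} \Omega_{i \bj k \bl}, \qquad P_{i \bj} = - \del_i \del_{\bj} \log \det g, \qquad Q^1_{i \bj} = g^{k \bl} g^{p \bq} T_{i k \bq} T_{\bj \bl p}.
\end{gather*}
The Chern scalar curvature is $s = \tr_g S = \tr_g P$. We identify a Hermitian tensor $\alpha_{i \bj}$ with the real form $\sqrt{-1} \alpha_{i \bj} dz^i \wedge d \bar{z}^j$. \emph{Pluriclosed flow} is the equation
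\begin{gather} \label{flow}
\dt g = - S + Q^1, \qquad g(0) = g_0,
\end{gather}
where $g_0$ is always assumed to be pluriclosed. By \cite{ST1} there is a unique solution on a maximal interval $[0, \tau)$, and it remains pluriclosed. Its Aeppli class is $[\omega_0 - t P_0]$, where $P_0 = P(g_0)$, and this gives an upper bound for $\tau$.

\begin{defn} The \emph{formal existence time} of $g_0$ is
\begin{gather*}
\tau^* = \sup \left\{ t \geq 0 \ | \ \mbox{the Aeppli class } [\omega_0 - t P_0] \mbox{ contains a positive form} \right\}.
\end{gather*}
\end{defn}

Streets and Tian conjectured that $\tau = \tau^*$ (\cite{ST2} Conjecture 5.2), in analogy with the theorem of Tian-Zhang \cite{TZ} for K\"ahler-Ricci flow. Streets \cite{S3} has recently proved this whenever $M$ admits a K\"ahler metric. Among non-K\"ahler surfaces the conjecture is known for standard Hopf surfaces and minimal surfaces of nonnegative Kodaira dimension, by work of Garcia-Fernandez, Jordan and Streets \cite{GJS}. It is also known for certain solvmanifolds, including the Inoue surfaces $S_M$, by work of Streets-Wang \cite{SW} and Fusi-Stanfield-Vezzoni \cite{FSV}. These non-K\"ahler results use a background metric with special curvature, and all have $\tau^* = \infty$.

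We say that a surface is of \emph{Class $\seven^+$} if it is minimal, of Class $\seven$, and has $b_2 > 0$. Our main theorem is the following.

\begin{thm} \label{mainthm} Let $(M^4, J)$ be a compact complex surface whose minimal model is not of Class $\seven^+$. For every pluriclosed metric $g_0$ on $M$, the solution to (\ref{flow}) exists on $[0, \tau^*)$.
\end{thm}

\noindent On a non-K\"ahler surface, $\tau^*$ is the first time at which the area of a $(-1)$-curve reaches zero, by the description of the positive cone in \cite{ST2}. Thus the flow is immortal on every Hopf and Inoue surface, and on their blowups it runs until an exceptional curve has shrunk. To our knowledge the theorem is new for all of the nonminimal non-K\"ahler surfaces it covers, and for Hopf surfaces which carry no Bismut-flat metric.

Our other two results hold on all surfaces. Theorem 1.4 of \cite{ST1} says that on a surface the full Chern curvature is unbounded at a finite singular time. This was extended to all dimensions by Ye \cite{Ye}, and an analogous statement for the Bismut-Ricci form was shown in \cite{ST2}. We show that on a surface a one-sided bound on the scalar curvature is enough. The corresponding blowup result for K\"ahler-Ricci flow is due to Zhang \cite{Zh}.

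\begin{thm} \label{scalarthm} Let $(M^4, g(t), J)$ be a solution to (\ref{flow}) on a compact complex surface, with maximal existence time $\tau < \infty$. Then
\begin{gather*}
\int_0^{\tau} \max_M s_+ \, dt = \infty, \qquad s_+ = \max \{s, 0\}.
\end{gather*}
\end{thm}

\noindent Finally, we show that a singularity before time $\tau^*$ would have to form quickly.

\begin{thm} \label{typeIthm} Let $(M^4, g(t), J)$ be a solution to (\ref{flow}) on a compact complex surface, with maximal existence time $\tau < \infty$. Suppose there are constants $C$ and $a < 2$ such that
\begin{gather} \label{slow}
- \frac{C}{\tau - t} \leq s \leq \frac{C}{(\tau - t)^a}.
\end{gather}
Then $\tau = \tau^*$. In particular, on a Class $\seven^+$ surface there is no finite time singularity of Type I, i.e.\ with $\brs{\Omega} \leq C / (\tau - t)$.
\end{thm}

\noindent We do not obtain the whole conjecture. It remains open for general non-K\"ahler manifolds with $n \geq 3$, and for surfaces exactly the following case is left.

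\begin{question} Does $\tau = \tau^*$ hold on Class $\seven^+$ surfaces and their blowups without the hypothesis (\ref{slow})?
\end{question}

Let us describe the method. As in \cite{S1}, \cite{S3}, we express the solution in terms of a background metric, a $(1,0)$-form $\beta$ and a function, and the problem is to bound this function from above. In \cite{S3} the background is K\"ahler, so that $\brs{\beta}$ is bounded, and the proof proceeds by Green's function estimates and Moser iteration. Here we couple $\beta$ to the weighted scalar curvature of \cite{S2}. The evolution of the resulting quantity is a sum of squares, plus a single term containing the torsion of the background. On a surface this term is controlled by the volume form.

The paper is organized as follows. Section 2 collects notation and evolution equations. In section 3 we prove the Harnack inequality and derive an extension criterion valid in all dimensions. Theorems \ref{scalarthm}, \ref{mainthm} and \ref{typeIthm} are proved in sections 4, 5 and 6 respectively.

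\section{Background Calculations}

From now on $g(t)$ is a solution to (\ref{flow}) on a finite interval $[0, \tau)$. Norms and traces are taken with respect to $g(t)$ unless otherwise indicated. The letters $C, c$ denote positive constants which are independent of the point of $M \times [0, \tau)$. We set $\gD = g^{p \bq} \N_p \N_{\bq}$ and $\square = \dt - \gD$, and use a dot for time derivatives.

Given a $(1,0)$-form $\xi$, let
\begin{gather*}
(\N \xi)_{p i} = \N_p \xi_i, \qquad (\Nb \xi)_{p \bq} = \del_{\bq} \xi_p, \qquad \divg \xi = g^{p \bq} \del_{\bq} \xi_p.
\end{gather*}
For a tensor $A_{p \bq}$ let $A^*_{p \bq} = \bar{A_{q \bp}}$, and define
\begin{gather*}
D \xi = \Nb \xi + (\Nb \xi)^* = \sqrt{-1} \left( \del \bar{\xi} - \delb \xi \right).
\end{gather*}
Two pluriclosed real $(1,1)$-forms are in the same Aeppli class if they differ by some $D \xi$. Observe that $\tr D \xi = 2 \Re \divg \xi$ and $D \del u = 2 \ddb \Re u$. Moreover, the $d$-exact real $(1,1)$-forms are precisely the forms $D \eta$ with $\del \eta = 0$.

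For a real $(1,1)$-form $\alpha$ let
\begin{gather*}
W(\alpha)_i = g^{p \bq} \left( \del_i \alpha_{p \bq} - \del_p \alpha_{i \bq} \right).
\end{gather*}
Thus $W$ vanishes on closed forms, and $w = W(\omega)$ is the trace of the torsion. Propositions 3.2 and 3.3 of \cite{ST1} give
\begin{gather} \label{basic}
\dt \omega = - \rho, \qquad \rho := P + D w, \qquad \divg w = - \tfrac{1}{2} \brs{T}^2.
\end{gather}
Lastly, working in a unitary frame, set
\begin{gather*}
(T \cdot A)_i = T_{i p \bq} A_{q \bp}, \qquad X(\xi)_{p \bq} = T_{i p \bq} \bar{\xi_i}.
\end{gather*}
Inner products are linear in the first variable, so that
\begin{gather} \label{algebra}
\IP{T \cdot A, \xi} = \IP{A, X(\xi)^*}, \qquad \IP{A^*, B^*} = \IP{B, A}.
\end{gather}

\begin{lemma} Given time dependent $(1,0)$-forms $\xi, \eta$ one has
\begin{align}
W(D \xi) =&\ \del \divg \xi - \gD \xi + T \cdot \Nb \xi, \label{WD}\\
\square \IP{\xi, \eta} =&\ \IP{\square \xi, \eta} + \IP{\xi, \square \eta} - \IP{\N \xi, \N \eta} \label{bochner}\\
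&\ - \IP{\Nb \xi, \Nb \eta} - \IP{X(\xi)^*, X(\eta)^*}. \notag
\end{align}
Moreover, for any smooth function $k > 0$,
\begin{gather} \label{parts}
\int_M (\divg \xi) \, k \, dV_g = - \int_M \IP{\xi, w + \del \log k} k \, dV_g.
\end{gather}
\begin{proof} Let $b = \Nb \xi$. The tensor $b^*_{p \bq} = \del_p \bar{\xi_q}$ does not contribute to $W(D \xi)$, while
\begin{gather*}
\del_i b_{p \bq} - \del_p b_{i \bq} = \N_i b_{p \bq} - \N_p b_{i \bq} + T_{i p}^k b_{k \bq}.
\end{gather*}
Taking the trace gives (\ref{WD}). Next, commuting derivatives gives $\N_{\bp} \N_p \eta_i = \gD \eta_i + S_{i \bk} \eta_k$, hence
\begin{gather*}
\gD \IP{\xi, \eta} = \IP{\gD \xi, \eta} + \IP{\xi, \gD \eta} + \IP{\N \xi, \N \eta} + \IP{\Nb \xi, \Nb \eta} + S_{j \bi} \xi_i \bar{\eta_j}.
\end{gather*}
The variation of the metric contributes $(S - Q^1)_{j \bi} \xi_i \bar{\eta_j}$ to $\dt \IP{\xi, \eta}$. Since $Q^1_{j \bi} \xi_i \bar{\eta_j} = \IP{X(\eta), X(\xi)}$, we obtain (\ref{bochner}). Finally, (\ref{parts}) follows from $\del_{\bq} (g^{p \bq} \det g) = g^{p \bq} \bar{w_q} \det g$.
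\end{proof}
\end{lemma}

We now introduce the auxiliary functions used throughout. Let $U$ and $\phi$ solve
\begin{gather*}
\square U = \tr_g g_0, \qquad \square \phi = \tfrac{1}{2} \brs{T}^2, \qquad U(0) = \phi(0) = 0.
\end{gather*}
Both are nonnegative. Up to a linear function of time $U$ is the potential of \cite{ST2}, and $\phi$ is the dilaton of \cite{S2}. Further set
\begin{gather*}
\UU(t) = 1 + \max_{M \times [0,t]} U, \qquad \ell = \log \frac{\det g}{\det g_0},\\
v = 2 \phi - \ell, \qquad V = w - \del \phi, \qquad r = P_0 + \ddb v.
\end{gather*}

\begin{lemma} \label{evolutions} One has $\rho = r + D V$ and
\begin{gather*}
\dot{\ell} = \brs{T}^2 - s, \qquad \dot{v} = s + 2 \gD \phi, \qquad \square v = \tr P_0,\\
\square \dot{v} = \IP{r, \rho}, \qquad \square V = T \cdot \left( r + (\Nb V)^* \right).
\end{gather*}
\begin{proof} Since $P = P_0 - \ddb \ell$ we have $r = P + 2 \ddb \phi$, hence $\rho = r + DV$. The formula for $\dot{\ell}$ is the trace of (\ref{flow}). It implies $\dot{v} = s + 2 \gD \phi = \tr r$, which is the equation for $\square v$. Differentiating $\dot{v} = \tr r$ in time gives the equation for $\square \dot{v}$. Next, as $r$ is closed, (\ref{WD}) yields
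\begin{gather*}
\dot{w} = T \cdot \rho - W(\rho) = T \cdot \left( \rho - \Nb V \right) - \del \divg V + \gD V.
\end{gather*}
By (\ref{basic}) we have $\dot{\phi} = - \divg V$, and the last equation follows.
\end{proof}
\end{lemma}

The next proposition summarizes the known regularity theory in the form we need.

\begin{prop} \label{known} \emph{(\cite{S1}, \cite{JS}, \cite{GJS})} One has
\begin{gather} \label{schwarz}
\square \tr_g g_0 \leq C (\tr_g g_0)^2, \qquad \tr_g g_0 + \tr_{g_0} g \leq e^{C \UU}, \qquad \brs{v} + \phi \leq C \UU.
\end{gather}
If $\UU$ is bounded on $[0, \tau)$, then the solution extends smoothly past time $\tau$.
\begin{proof} The first inequality follows from the Schwarz lemma (\cite{S1} Lemma 6.2). By \cite{GJS}, the solution induces Hermitian metrics $G(t)$ on a fixed holomorphic vector bundle, smoothly isomorphic to $T^{1,0} \oplus \Lambda^{1,0}$, such that
\begin{gather*}
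G^{-1} \dot{G} = - \tr_g \Omega^G, \qquad \det G = \det G_0, \qquad \tr_{G_0} G \geq \tr_g g_0 + \tr_{g_0} g.
\end{gather*}
Furthermore, the solution extends past $\tau$ if $G(t)$ stays uniformly equivalent to $G_0$ (\cite{JS}, \cite{GJS}). The usual pointwise calculation for Hermitian-Yang-Mills flow (\cite{Simpson} Lemma 3.1) gives $\square \log \tr_{G_0} G \leq C \tr_g g_0$, so that $\tr_{G_0} G \leq 2n e^{C U}$. This proves the second inequality and the extension statement. Lastly, $\brs{v} \leq C U$ by Lemma \ref{evolutions} and the maximum principle, and $2 \phi = v + \ell \leq C \UU$.
\end{proof}
\end{prop}

\section{A Harnack Inequality and Regularity}

In this section the dimension is arbitrary. Equation (\ref{betanorm}) below is known (\cite{S1}, \cite{S3}). The case $\kappa = 0$ of (\ref{harnack}) is the evolution of the weighted scalar curvature found in \cite{S2}, which is identified with $2 H_0$ in \cite{S3}. The new point is that the two combine into a sum of squares. The idea of using scalar curvature to control the Laplacian of a solution to the heat equation appears for Ricci flow in \cite{BZ}.

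\begin{prop} \label{harnackprop} Let $\beta$ and $\hat{w}$ be time dependent $(1,0)$-forms such that
\begin{gather} \label{betaeqn}
\square \beta = - T \cdot \Nb \beta - \hat{w}.
\end{gather}
Set $A = r + (\Nb V)^* - X(V)^*$ and $B = \Nb \beta + X(\beta)^*$. Then
\begin{gather} \label{betanorm}
\square \brs{\beta}^2 = - \brs{\N \beta}^2 - \brs{B}^2 - 2 \Re \IP{\hat{w}, \beta}.
\end{gather}
Suppose also that $\psi$ is a function such that $\square \psi = \IP{\Nb \beta, \rho}$. For $\kappa \in \mathbb R$ let
\begin{gather*}
H_{\kappa} = \dot{v} + 2 \kappa \Re \psi - \brs{V - \kappa \beta}^2.
\end{gather*}
Then
\begin{gather} \label{harnack}
\square H_{\kappa} = \brs{\N (V - \kappa \beta)}^2 + \brs{A + \kappa B}^2 - 2 \kappa \Re \IP{\hat{w}, V - \kappa \beta}.
\end{gather}
\begin{proof} Write $b = \Nb \beta$ and $z = \Nb V$, so that $\rho = r + z + z^*$. By (\ref{algebra}) and (\ref{bochner}),
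\begin{gather*}
\square \brs{\beta}^2 = - 2 \Re \IP{b, X(\beta)^*} - 2 \Re \IP{\hat{w}, \beta} - \brs{\N \beta}^2 - \brs{b}^2 - \brs{X(\beta)}^2,
\end{gather*}
which is (\ref{betanorm}). In the same way Lemma \ref{evolutions} gives
\begin{align*}
\square \brs{V}^2 =&\ 2 \Re \IP{r + z^*, X(V)^*} - \brs{\N V}^2 - \brs{z}^2 - \brs{X(V)}^2,\\
\square \dot{v} =&\ \brs{r}^2 + 2 \Re \IP{r, z^*}.
\end{align*}
Subtracting, we find
\begin{gather} \label{H0}
\square \left( \dot{v} - \brs{V}^2 \right) = \brs{\N V}^2 + \brs{A}^2.
\end{gather}
For the mixed term we compute
\begin{align*}
\square \IP{\beta, V} =&\ - \IP{b, X(V)^*} - \IP{\hat{w}, V} + \IP{X(\beta)^*, r + z^*}\\
&\ - \IP{\N \beta, \N V} - \IP{b, z} - \IP{X(\beta)^*, X(V)^*}.
\end{align*}
Adding $\square \psi = \IP{b, r + z + z^*}$ cancels the term $\IP{b, z}$, and what remains factors as
\begin{gather} \label{mixed}
\square \left( \psi + \IP{\beta, V} \right) = \IP{B, A} - \IP{\N \beta, \N V} - \IP{\hat{w}, V}.
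\end{gather}
Since $H_{\kappa} = \dot{v} - \brs{V}^2 + 2 \kappa \Re \left( \psi + \IP{\beta, V} \right) - \kappa^2 \brs{\beta}^2$, equation (\ref{harnack}) follows from (\ref{betanorm}), (\ref{H0}) and (\ref{mixed}).
\end{proof}
\end{prop}

\noindent Applying the maximum principle to (\ref{H0}) gives a constant $C_0$ such that
\begin{gather} \label{vdot}
\brs{V}^2 \leq \dot{v} + C_0.
\end{gather}
Our first use of the case $\kappa \neq 0$ shows that exact forms are negligible compared to $v$.

\begin{cor} \label{exactcor} Let $\gamma$ be a fixed $d$-exact real $(1,1)$-form, and let $u_{\gamma}$ solve $\square u_{\gamma} = \tr \gamma$ with $u_{\gamma}(0) = 0$. For every $\epsilon > 0$ there is a constant $C(\gamma, \epsilon)$ such that
\begin{gather*}
\brs{u_{\gamma}} \leq \epsilon v + C(\gamma, \epsilon).
\end{gather*}
\begin{proof} Write $\gamma = D \eta$ with $\del \eta = 0$. Let $u$ solve $\square u = \divg \eta$ with $u(0) = 0$, so that $u_{\gamma} = 2 \Re u$. Set $\beta = \eta + \del u$ and $\psi = \divg \beta = \dot{u}$. Then $\dot{\beta} = \del \divg \beta$, and therefore $\square \psi = \IP{\Nb \beta, \rho}$. Since $D \beta$ is closed, (\ref{WD}) shows that (\ref{betaeqn}) holds with $\hat{w} = 0$. By (\ref{harnack}) and the maximum principle, $\dot{v} + \kappa \dot{u}_{\gamma} \geq H_{\kappa} \geq - C(\gamma, \kappa)$. Now take $\kappa = \pm 1/\epsilon$ and integrate in time.
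\end{proof}
\end{cor}

\begin{thm} \label{criterion} Let $(M^{2n}, g(t), J)$ be a solution to (\ref{flow}) on $[0, \tau)$, $\tau < \infty$. Let $\theta \geq 0$, and suppose $\sigma$ is a positive form in the Aeppli class $[\omega_0 - \theta P_0]$ such that
\begin{gather} \label{source}
\brs{W(\sigma)}^2 \leq C e^{- \phi} \tr_g g_0.
\end{gather}
If $\theta > \tau$, or if $v$ is bounded above, then the solution extends smoothly past time $\tau$.
\begin{proof} We first construct potentials, following \cite{S1}. Write $\sigma = \omega_0 - \theta P_0 - D \beta_0$, and let $u$ solve the linear equation
\begin{gather*}
\square u = \divg \left( \beta_0 - \int_0^t w \right), \qquad u(0) = 0.
\end{gather*}
Define
\begin{gather*}
\beta = \beta_0 - \int_0^t w + \del u, \qquad \psi = \divg \beta - \phi, \qquad F = \int_0^t \ell - 2 \Re u - (\theta - t) v.
\end{gather*}
Then $\dot{u} = \divg \beta$ and $\dot{\beta} = - w + \del \divg \beta$. Integrating (\ref{basic}) in time gives
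\begin{gather} \label{decomp}
\omega = \sigma + (\theta - t) r + D \beta + \ddb F.
\end{gather}
Applying $W$ to (\ref{decomp}) and using (\ref{WD}), we see that $\beta$ satisfies (\ref{betaeqn}) with $\hat{w} = W(\sigma)$. Also $\square \divg \beta = \IP{\Nb \beta, \rho} - \divg w$, so $\square \psi = \IP{\Nb \beta, \rho}$ by (\ref{basic}). Thus Proposition \ref{harnackprop} applies.

Since $\ell + v = 2 \phi$, we have
\begin{gather} \label{Fdot}
\dot{F} = - 2 \Re \psi - (\theta - t) \dot{v}.
\end{gather}
Combining this with the trace of (\ref{decomp}) yields $\square F = \tr \sigma + 2 \phi - n \geq c \tr_g g_0 - n$. As $F(0) = 0$, it follows that
\begin{gather} \label{Flower}
c U \leq F + n \tau.
\end{gather}

We next bound $H_{\kappa}$ from below, for a fixed $\kappa > 0$. By (\ref{betanorm}) and (\ref{source}) we have $\square \brs{\beta}^2 \leq \brs{\beta}^2 + C \tr_g g_0$, hence $\brs{\beta}^2 \leq C \UU$. Furthermore,
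\begin{gather*}
- \square e^{- \phi} = e^{- \phi} \left( \tfrac{1}{2} \brs{T}^2 + \brs{\del \phi}^2 \right) \geq c e^{- \phi} \brs{V}^2.
\end{gather*}
Using (\ref{harnack}) and (\ref{source}) we conclude
\begin{gather*}
\square H_{\kappa} \geq - C \left( \tr_g g_0 + e^{- \phi} \brs{V}^2 + \brs{\beta}^2 \right) \geq - C \square \left( U - e^{- \phi} \right) - C \UU.
\end{gather*}
Since $\UU$ is nondecreasing, the maximum principle gives $H_{\kappa} \geq - C \UU$. In particular $- 2 \kappa \Re \psi \leq \dot{v} + C \UU$, and so by (\ref{Fdot}),
\begin{gather*}
\dot{F} \leq \left( \kappa^{-1} - \theta + t \right) \dot{v} + C \UU.
\end{gather*}

Recall from (\ref{vdot}) that $\dot{v} \geq - C_0$. If $\theta > \tau$ we choose $\kappa^{-1} = \theta - \tau$. The coefficient of $\dot{v}$ is then negative, so $\dot{F} \leq C \UU$. If instead $v$ is bounded above we choose $\kappa = 1$, and obtain $\dot{F} \leq C (\dot{v} + C_0) + C \UU$. In either case we may integrate in time at a fixed point of $M$ and use (\ref{Flower}) to get
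\begin{gather*}
\UU(t) \leq C + C \int_0^t \UU.
\end{gather*}
By Gronwall's inequality $\UU$ is bounded, and Proposition \ref{known} finishes the proof.
\end{proof}
\end{thm}

\noindent If $\sigma$ is K\"ahler then $W(\sigma) = 0$. On a K\"ahler manifold every positive Aeppli class contains a K\"ahler form (\cite{S3} Lemma 2.1), so Theorem \ref{criterion} also recovers the existence theorem of \cite{S3}.

\section{Scalar Curvature on Surfaces}

For the rest of the paper $n = 2$. We use two algebraic facts special to this dimension. The first is the identity $\brs{T}^2 = 2 \brs{w}^2$, and the second is the following lemma.

\begin{lemma} \label{sourcelemma} Given a fixed real $(1,1)$-form $\sigma$ on a surface, one has
\begin{gather*}
\brs{W(\sigma)}^2 \leq C \brs{\del \sigma}_{g_0}^2 e^{v - 2 \phi} \tr_g g_0.
\end{gather*}
\begin{proof} Choose coordinates at a point so that $g_0$ is the identity and $g$ is diagonal with entries $\lambda_1, \lambda_2$. Then $\brs{W(\sigma)_1} \leq C \lambda_2^{-1} \brs{\del \sigma}_{g_0}$ and $\brs{W(\sigma)_2} \leq C \lambda_1^{-1} \brs{\del \sigma}_{g_0}$. Therefore
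\begin{gather*}
\brs{W(\sigma)}^2 \leq C \brs{\del \sigma}^2_{g_0} \frac{1}{\lambda_1 \lambda_2} \left( \frac{1}{\lambda_1} + \frac{1}{\lambda_2} \right),
\end{gather*}
and $\lambda_1 \lambda_2 = e^{\ell} = e^{2 \phi - v}$.
\end{proof}
\end{lemma}

\begin{prop} \label{vbound} Let $(M^4, g(t), J)$ be a solution to (\ref{flow}), and let $K(t) = \max_M s_+$. Then
\begin{gather*}
v(\cdot, t) \leq 2 C_0 t + 3 \int_0^t K.
\end{gather*}
\begin{proof} At a spatial maximum of $\phi$ we have $V = w$ and $\gD \phi \leq 0$. At such a point (\ref{vdot}) and Lemma \ref{evolutions} give
\begin{gather*}
\dot{\phi} = \gD \phi + \brs{w}^2 \leq \gD \phi + \dot{v} + C_0 = 3 \gD \phi + s + C_0 \leq K + C_0.
\end{gather*}
Hence $\phi \leq C_0 t + \int_0^t K$. Also $\dot{\ell} \geq - K$, and the result follows since $v = 2 \phi - \ell$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{scalarthm}] Suppose $\int_0^{\tau} K < \infty$. Then $v$ is bounded above by Proposition \ref{vbound}. By Lemma \ref{sourcelemma}, condition (\ref{source}) holds for $\sigma = \omega_0$. Theorem \ref{criterion} with $\theta = 0$ now contradicts the maximality of $\tau$.
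\end{proof}

\section{Maximal Existence on Surfaces}

In this section we prove Theorem \ref{mainthm}. We will bound $v$ away from the exceptional curves, and choose a background metric which is K\"ahler near them. The choice of background relies on Buchdahl's Nakai-Moishezon criterion.

\begin{thm} \label{buchdahl} \emph{(\cite{Buchdahl})} Let $(M^4, J)$ be a compact complex surface with pluriclosed metric $\sigma$, and let $\alpha$ be a real $(1,1)$-form with $\del \delb \alpha = 0$. Suppose $\int_M \alpha^2 > 0$, $\int_M \alpha \wedge \sigma > 0$, and $\int_{\Sigma} \alpha > 0$ for every irreducible curve $\Sigma$ of negative self-intersection. Then $\alpha + \ddb f > 0$ for some $f \in C^{\infty}(M)$.
\end{thm}

\noindent The following consequence underlies the description of the positive cone in \cite{ST2}.

\begin{lemma} \label{positivity} Let $(M^4, J)$ be a compact non-K\"ahler surface with pluriclosed metric $\sigma$. For every $(1,0)$-form $\xi$ there is a $d$-exact real $(1,1)$-form $\gamma$ such that $\sigma + D \xi + \gamma > 0$.
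\begin{proof} We claim that some exact real $(1,1)$-form $\gamma_0$ has $\int_M \sigma \wedge \gamma_0 > 0$. Otherwise $\int_M \sigma \wedge D \eta = 0$ whenever $\del \eta = 0$. Applying this to $\eta$ and $\sqrt{-1} \eta$, we see that $\del \sigma$ pairs trivially with every $\delb$-closed $(0,1)$-form. By Serre duality $\del \sigma = \delb \mu$ for a $(2,0)$-form $\mu$. Then $\sigma - \mu - \bar{\mu}$ is a Hermitian-symplectic form, so $M$ is K\"ahler (\cite{ST1} Proposition 1.6). This proves the claim.

Let $\alpha = \sigma + D \xi + m \gamma_0$. By Stokes Theorem $\int_{\Sigma} \alpha = \int_{\Sigma} \sigma > 0$ for every curve $\Sigma$, and
\begin{gather*}
\int_M \alpha^2 = \int_M (\sigma + D \xi)^2 + 2 m \int_M \sigma \wedge \gamma_0.
\end{gather*}
For $m$ large this integral and $\int_M \alpha \wedge \sigma$ are positive. We apply Theorem \ref{buchdahl} and take $\gamma = m \gamma_0 + \ddb f$.
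\end{proof}
\end{lemma}

Now let $M$ be non-K\"ahler, let $\pi : M \to M_0$ be the map to its minimal model, and let $E \subset M$ be the exceptional set, which may be empty.

\begin{lemma} \label{background} Every Aeppli class on $M$ which contains a positive form contains a positive form which is closed in a neighborhood of $E$.
\begin{proof} Let $\sigma$ be a positive form in the class. The map $\pi^*$ is an isomorphism on $H^{0,1}_{\delb}$ and preserves the Serre duality pairing, so it is an isomorphism on $H^{2,1}_{\delb}$. Thus
\begin{gather*}
\del \sigma = \pi^* \Theta + \delb \mu,
\end{gather*}
where $\Theta$ is a $\delb$-closed $(2,1)$-form on $M_0$ and $\mu$ is a $(2,0)$-form on $M$. Using the Dolbeault lemma and cutoff functions, we may assume that $\Theta$ vanishes near the finite set $\pi(E)$.

On a surface, a $(2,0)$-form is $L^2$-orthogonal to $\del \Lambda^{1,0}$ exactly when it is holomorphic. By the Hodge decomposition for $\del$, the form $\mu$ is therefore holomorphic plus $\del$-exact. Since $\del D \xi = \sqrt{-1} \, \delb \del \xi$, we can find $\xi$ such that $\del (\sigma + D \xi) = \pi^* \Theta$. So $\sigma + D \xi$ is closed near $E$. Adding the exact form given by Lemma \ref{positivity} makes it positive, and changes neither its exterior derivative nor its Aeppli class.
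\end{proof}
\end{lemma}

\begin{prop} \label{vaway} Suppose $c_1(M_0) = 0$ in $H^2(M_0, \mathbb R)$. Then $v$ is bounded above on $Y \times [0, \tau)$ for every compact set $Y \subset M \setminus E$.
\begin{proof} Fix a Hermitian metric $h$ on $M_0$, and define $j$ by $\pi^* dV_h = j \, dV_{g_0}$. The function $j$ is smooth, nonnegative, and vanishes exactly on $E$. By hypothesis the form $\gamma = \pi^* P(h)$ is exact, and on $M \setminus E$ we have $P_0 = \gamma + \ddb \log j$. By Lemma \ref{evolutions},
\begin{gather*}
\square \left( v - u_{\gamma} + \log j \right) = 0 \qquad \mbox{on } M \setminus E.
\end{gather*}
This function tends to $- \infty$ along $E$, so the maximum principle gives $v \leq u_{\gamma} - \log j + C$. By Corollary \ref{exactcor} we have $u_{\gamma} \leq \frac{1}{2} v + C$. Therefore $v \leq C - 2 \log j$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm}] If $M$ is K\"ahler the result is contained in \cite{S3}, so assume it is not. By the Kodaira classification \cite{BHPV}, $M_0$ is a Kodaira surface, a properly elliptic surface, or a Class $\seven$ surface with $b_2 = 0$. In each case $c_1^2(M_0) = 0$. On a non-K\"ahler surface the intersection form is negative definite on real classes of type $(1,1)$ (\cite{BHPV} Chapter IV.2), hence $c_1(M_0) = 0$ in $H^2(M_0, \mathbb R)$.

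Suppose $\tau < \tau^*$ and fix $\theta \in (\tau, \tau^*)$. By Lemma \ref{background} there is a positive form $\sigma \in [\omega_0 - \theta P_0]$ such that $\del \sigma$ has compact support in $M \setminus E$. By Proposition \ref{vaway}, $v$ is bounded above on this support. Since $\phi \geq 0$, Lemma \ref{sourcelemma} shows that (\ref{source}) holds on all of $M$. Theorem \ref{criterion} then extends the solution past $\tau$, a contradiction.
\end{proof}

\section{Class VII Surfaces}

On a Class $\seven^+$ surface $c_1^2 = - b_2 < 0$, and we have no substitute for Proposition \ref{vaway}. In this section we give a different argument, valid on any non-K\"ahler surface. The idea is to average over a solution to the conjugate heat equation which is concentrated where $U$ is largest. This produces a positive current of large mass, and we estimate its pairing with $\omega(t)$ in two ways. The entropy calculation in the first lemma is modeled on \cite{Perelman}.

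Given $t_1 < \tau$ and a smooth positive probability measure $\nu_{t_1}$, solving the conjugate heat equation backward in time gives smooth positive probability measures $\nu_t = k(t) \, dV_{g(t)}$ on $[0, t_1]$ such that
\begin{gather} \label{conjugate}
\frac{d}{dt} \int_M u \, d \nu_t = \int_M \square u \, d \nu_t
\end{gather}
for every smooth $u$. We set $Z = w + \del \log k$.

\begin{lemma} \label{entropy} Suppose the maximal existence time $\tau$ is finite and $s \geq - C / (\tau - t)$. There is a sequence of times $t_1 \to \tau$, and for each a choice of $\nu_{t_1}$, such that $\Lambda := \UU(t_1) \to \infty$ and
\begin{gather*}
\int_M U \, d \nu_{t_1} \geq \frac{\Lambda}{2}, \qquad \int_0^{t_1} \int_M \brs{Z}^2 d \nu_t \, dt \leq C \Lambda,
\end{gather*}
where $C$ is independent of $t_1$.
\begin{proof} By Proposition \ref{known}, $\UU(t) \to \infty$ as $t \to \tau$. The maximum principle and (\ref{schwarz}) show that $\UU$ is locally Lipschitz with $\UU' \leq e^{C \UU}$. Integrating from $t$ to $\tau$ gives $e^{- C \UU(t)} \leq C (\tau - t)$, and so
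\begin{gather} \label{logbound}
\log \frac{\tau}{\tau - t} \leq C \UU(t).
\end{gather}
Choose times $t_1 \to \tau$ and points $x$ such that $U(x, t_1) = \Lambda - 1$.

We first bound the gradient of $U$. Let $y = \tr_g g_0$. By (\ref{WD}), the form $\del U$ satisfies (\ref{betaeqn}) with $\hat{w} = - \del y$, so (\ref{betanorm}) gives $\square \brs{\del U}^2 \leq \brs{\del U}^2 + \brs{\del y}^2$. By (\ref{schwarz}) we have $\square y^2 \leq C y^3 - 2 \brs{\del y}^2$. Thus on $[0, t_1]$,
\begin{gather*}
\square \left( \brs{\del U}^2 + y^2 \right) \leq \brs{\del U}^2 + e^{C \Lambda}.
\end{gather*}
It follows from the maximum principle and (\ref{schwarz}) that $\brs{\del U}_{g_0} \leq e^{C \Lambda}$. Hence $U(\cdot, t_1) \geq \Lambda - 2$ on a $g_0$-ball about $x$ of radius $e^{- C \Lambda}$. This ball has $g(t_1)$-volume at least $e^{- C \Lambda}$, for a larger $C$. We can therefore choose $\nu_{t_1}$ giving it mass at least $\frac{3}{4}$, with $k(t_1) \leq e^{C \Lambda}$. As $U \geq 0$, the first claim holds once $\Lambda$ is large.

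Since $\nu_t$ has constant mass, $\int_M (\del_t \log k + \dot{\ell}) \, d \nu_t = 0$. Using (\ref{conjugate}) and (\ref{parts}) we compute
\begin{align*}
\frac{d}{dt} \int_M \log k \, d \nu_t =&\ \int_M \left( s - \brs{T}^2 + \Re \IP{Z - w, Z} \right) d \nu_t\\
\geq&\ \int_M \left( \tfrac{1}{2} \brs{Z}^2 - 2 \brs{T}^2 \right) d \nu_t - \frac{C}{\tau - t}.
\end{align*}
The integral $\int_M \log k \, d\nu_t$ is at most $C \Lambda$ at time $t_1$, and at least $- \log \Vol(g_0)$ at time $0$ by Jensen's inequality. Moreover,
\begin{gather*}
\int_0^{t_1} \int_M \brs{T}^2 d \nu_t \, dt = 2 \int_M \phi \, d \nu_{t_1} \leq C \Lambda.
\end{gather*}
Integrating in time and applying (\ref{logbound}) gives the second claim.
\end{proof}
\end{lemma}

Fix $t_1$ and $\nu_t$ as in Lemma \ref{entropy}. For a real $(1,1)$-form $\alpha$ and $t \leq t_1$, let
\begin{gather*}
\Gamma_t(\alpha) = \int_t^{t_1} \int_M \tr_{g(t')} \alpha \, d \nu_{t'} \, dt', \qquad N(t) = \Gamma_t(\omega(t)).
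\end{gather*}

\begin{prop} \label{upper} Suppose (\ref{slow}) holds with $1 < a < 2$. There is a constant $C$, independent of $t_0$ and $t_1$, such that for $0 \leq t_0 \leq t_1$,
\begin{gather*}
N(t_0) \leq C (\tau - t_0)^{2 - a} \Lambda.
\end{gather*}
\begin{proof} We have $N(t_1) = 0$ and
\begin{gather*}
- N'(t) = 2 + \Gamma_t(r(t)) + \Gamma_t(DV(t)).
\end{gather*}
Apply (\ref{conjugate}) first to $v$, and then to the time independent function $v(\cdot, t)$. Since $r = P_0 + \ddb v$, this gives
\begin{gather*}
\Gamma_t(r(t)) = \int_M \left( v(\cdot, t_1) - v(\cdot, t) \right) d \nu_{t_1} \leq C \Lambda.
\end{gather*}
For the last term we use (\ref{parts}) and the inequality $\brs{\xi}^2_{g(t')} \leq \brs{\xi}^2_{g(t)} \tr_{g(t')} g(t)$ to obtain
\begin{gather*}
\brs{\Gamma_t(DV(t))} \leq 2 \int_t^{t_1} \int_M \brs{V(t)}_{g(t)} \brs{Z(t')}_{g(t')} \left( \tr_{g(t')} g(t) \right)^{\frac{1}{2}} d \nu_{t'} \, dt'.
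\end{gather*}
Let $N^* = \max_{[t_0, t_1]} N$, and let $I \subset [t_0, t_1]$ be an interval. By the Cauchy-Schwarz inequality, Fubini's theorem and Lemma \ref{entropy},
\begin{gather} \label{CS}
\int_I \brs{\Gamma_t(DV(t))} dt \leq C \left( \Lambda \max_M \int_I \brs{V}^2 dt \right)^{\frac{1}{2}} \left( \brs{I} N^* \right)^{\frac{1}{2}}.
\end{gather}
By (\ref{vdot}), Proposition \ref{vbound} and (\ref{slow}), at every point of $M$ we have
\begin{gather*}
\int_0^t \brs{V}^2 \leq v(\cdot, t) + C_0 t \leq C (\tau - t)^{1 - a}.
\end{gather*}
Set $\delta = \tau - t_0$, and for $m \geq 0$ let $I_m$ be the set of $t \leq t_1$ with $2^{-m-1} \delta \leq \tau - t \leq 2^{-m} \delta$. For $I = I_m$ the right hand side of (\ref{CS}) is at most $C ( (2^{-m} \delta)^{2-a} \Lambda N^* )^{1/2}$. These terms are summable since $a < 2$, and so
\begin{gather*}
N^* \leq C \delta \Lambda + C \left( \delta^{2 - a} \Lambda N^* \right)^{\frac{1}{2}}.
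\end{gather*}
The result follows, as $\delta \leq C \delta^{2-a}$.
\end{proof}
\end{prop}

\begin{prop} \label{lower} Suppose $M$ is non-K\"ahler and $\tau < \tau^*$. There are a constant $c > 0$, independent of $t_0$ and $t_1$, and constants $C(t_0)$, independent of $t_1$, such that for $0 \leq t_0 \leq t_1$,
\begin{gather*}
N(t_0) \geq c \Lambda - C(t_0).
\end{gather*}
\begin{proof} Fix $\theta \in (\tau, \tau^*)$ and a positive form $\sigma \in [\omega_0 - \theta P_0]$, and let $8c = 1 - \tau / \theta$. For some $\xi$ depending on $t_0$ we have
\begin{gather*}
\omega(t_0) = \left( 1 - \frac{t_0}{\theta} \right) \omega_0 + \frac{t_0}{\theta} \sigma + D \xi \geq 8 c \, \omega_0 + D \xi.
\end{gather*}
Applying Lemma \ref{positivity} to the metric $4 c \, \omega_0$ gives an exact form $\gamma$, depending on $t_0$, such that $\omega(t_0) \geq 4 c \, \omega_0 - \gamma$. By Corollary \ref{exactcor} and (\ref{schwarz}) we have $u_{\gamma}(\cdot, t_1) \leq c \Lambda + C(t_0)$. Hence (\ref{conjugate}) and Lemma \ref{entropy} yield
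\begin{gather*}
\Gamma_0(\omega(t_0)) \geq \int_M \left( 4 c \, U - u_{\gamma} \right) d \nu_{t_1} \geq c \Lambda - C(t_0).
\end{gather*}
Finally, $\Gamma_0(\omega(t_0)) - N(t_0) \leq C(t_0)$ because the solution is smooth on $[0, t_0]$.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{typeIthm}] Suppose $\tau < \tau^*$. By \cite{S3} the surface is not K\"ahler. Increasing $a$ if necessary, we may assume $1 < a < 2$. Propositions \ref{upper} and \ref{lower} give
\begin{gather*}
c \Lambda \leq C (\tau - t_0)^{2 - a} \Lambda + C(t_0).
\end{gather*}
Fix $t_0$ so close to $\tau$ that $C (\tau - t_0)^{2-a} \leq \frac{c}{2}$. Then $\Lambda$ stays bounded as $t_1 \to \tau$, contradicting Lemma \ref{entropy}. Hence $\tau = \tau^*$. The last statement of the theorem follows because $\tau^* = \infty$ on a minimal non-K\"ahler surface.
\end{proof}

\end{document}
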